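\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,latexsym}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\A{{\mathbb A}}
\def\P{{\mathbb P}}
\def\O{{\mathcal O}}
\def\fk{{\mathfrak k}}
\def\fp{{\mathfrak p}}
\def\fm{{\mathfrak m}}
\def\Fb{{\overline F}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}{\noindent {\bf Proof:}}{$\Box$ \vspace{2 ex}}

\title{Galois groups of random symmetric integer matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
What proportion of the symmetric $n\times n$ matrices with integer entries in $[-H,H]$ have a characteristic polynomial whose Galois group is smaller than $S_n$? The matrices with an integer eigenvalue already make up a proportion $\gg H^{1-n}\log H$, whereas general bounds for thin sets cannot give less than $H^{-1}$. We prove that $H^{1-n}\log H$ is the true order of magnitude for every $n\geq2$, and obtain an asymptotic formula for $n\geq5$. This settles van der Waerden's problem for symmetric matrices. The upper bounds use the recent uniform Bombieri--Lang theorem of Alp\"oge et al.
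\end{abstract}

\section{Introduction}

Let $n\geq2$ and put $N=n(n+1)/2$. For a symmetric $n\times n$ integer matrix $A$, write $|A|$ for the largest absolute value of an entry, and $G_A$ for the Galois group of its characteristic polynomial $\chi_A$. Let $E_n(H)$ be the number of such $A$ with $|A|\leq H$ and $G_A\neq S_n$. By Hilbert's Irreducibility Theorem, $E_n(H)=o(H^N)$. Our aim is to find the true size of $E_n(H)$.

For monic polynomials with coefficients in $[-H,H]$, the corresponding problem was posed by van der Waerden~\cite{vdw} in 1936. It was solved by Bhargava~\cite{Bh}, who showed that the exceptions have proportion $O(1/H)$ in each degree $n\geq3$. Anderson, Chow, Dietmann, Hokken, Koymans, Lemke Oliver, Sawin and Shusterman, and also Entin, then proved that irreducible exceptions are rarer still (see \cite[\S1.1]{BP}). Most recently, Ben-Porath~\cite{BP} has bounded their number by $O(H^{\lceil n/2\rceil+1})$ for $n\geq6$.

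For matrices much less is known. Rivin~\cite{Rivin} studied the problem for arbitrary integer matrices. Browning, Gundlach and Sawin~\cite[Proposition~5.1]{BGS} showed that, for $n\geq4$, a proportion $O(H^{-1+\epsilon})$ of these have a proper primitive Galois group. Symmetric matrices have been treated mainly with bounded entries and $n\to\infty$, as in~\cite{FJSS}. For fixed $n$, Cohen's large sieve bound~\cite{Cohen} gives
$$E_n(H)=O(H^{N-1/2}\log H).$$
Estimates valid for all thin sets, such as those in~\cite{BCSSV}, can save at most one power of $H$. In the other direction, Eskin and Katznelson~\cite{EK} proved that the number of singular symmetric integer matrices with $|A|\leq H$ has order $H^{N-n}\log H$. Adding scalar matrices to these gives
$$E_n(H)\gg H^{N-n+1}\log H.$$

We show that this lower bound is sharp.

\begin{theorem}\label{main1}
For every $n\geq2$ we have $E_n(H)\asymp H^{N-n+1}\log H$. If $n\geq5$, then
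$$E_n(H)=c_nH^{N-n+1}\log H+O(H^{N-n+1}),$$
where the constant $c_n>0$ is given by $(\ref{cn})$.
\end{theorem}

\smallskip\noindent
{\bf Specific Galois groups.}
For a permutation group $G\subset S_n$, let $E_n(G,H)$ count the symmetric integer matrices with $|A|\leq H$ that have distinct eigenvalues and for which $G_A$ is conjugate to a subgroup of $G$. Let $\nu(G)$ be the number of transpositions of $S_n$ that do {\it not} lie in $G$. Each missing transposition saves a fixed power of $H$:

\begin{theorem}\label{main2}
For any $G\subset S_n$ and $\epsilon>0$, we have
$$E_n(G,H)=O(H^{N-(1-\theta)\nu(G)+\epsilon}),$$
where we may take
\begin{enumerate}
\item[{\rm (i)}] $\theta=2/3$ in all cases;
\item[{\rm (ii)}] $\theta=1/2$ if $G$ contains $(ij)$ whenever it contains a $3$-cycle $(ijk)$;
\item[{\rm (iii)}] $\theta=1/3$ if $G=S_k\times S_{n-k}$.
\end{enumerate}
\end{theorem}

For proper transitive groups the saving is thus quadratic in $n$.

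\begin{corollary}\label{main3}
Let $G\neq S_n$ be a transitive subgroup of $S_n$.
\begin{enumerate}
\item[{\rm (a)}] If $G=A_n$, then $E_n(G,H)=O(H^{n(n+2)/3+\epsilon})$.
\item[{\rm (b)}] If $G\neq A_n$ is primitive, then $E_n(G,H)=O(H^{n(n+3)/4+\epsilon})$.
\item[{\rm (c)}] If $G$ is imprimitive, then $E_n(G,H)=O(H^{N-n^2/8+\epsilon})$.
\end{enumerate}
\end{corollary}

One might expect almost every matrix counted by $E_n(H)$ to have an integer eigenvalue. This is true in all dimensions but one.

\begin{theorem}\label{main4}
Let $n\geq3$. If $n\neq4$, then only $O(H^{N-n+5/6+\epsilon})$ of the matrices counted by $E_n(H)$ have no integer eigenvalue. If $n=4$, then $\asymp H^7\log H$ of them, a positive proportion, have $\chi_A$ irreducible and $G_A$ contained in a dihedral group $D_4$ of order~$8$.
\end{theorem}

All four results depend on the uniform Bombieri--Lang theorem of Alp\"oge et al.~\cite{Al}. That theorem was announced in December 2026, with a proof written in Lean. We do not reprove it, and we use it only in the form recorded in Theorem~\ref{ubl}.

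\bigskip\noindent
{\bf Methods and sketch of proof.}
We sort the matrices counted by $E_n(H)$ into three classes.

\medskip\noindent {\bf Case I.}
Matrices with a simple integer eigenvalue are counted by summing over the eigenvector. This is a lattice point problem of the kind solved in~\cite{EK}, and it supplies the main term.

\medskip\noindent {\bf Case II.}
The main difficulty lies with matrices whose eigenvalues are distinct and irrational. Bhargava's proof in~\cite{Bh} rests on the fact that, when the Galois group contains no transposition, every ramified prime divides the discriminant at least twice. Ben-Porath~\cite{BP} applied the same principle along divisors, to build differential forms with small poles on subvarieties of $\A^n/G$ out of differences of roots. He also showed how the Bombieri--Lang theorem turns such forms into bounds for integral points. We use both ideas.

For matrices the eigenvalues are not enough: a form of top degree must also record the motion of the eigenvectors. When eigenvalues of a complex symmetric matrix collide, the eigenvectors may become isotropic, and the forms describing their motion acquire poles. These poles must be cancelled by further differences of eigenvalues. If they were as large as those of $\prod_{i<j}(\lambda_i-\lambda_j)^{-1}$, no saving would remain. Our main new ingredient, Proposition~\ref{poles}, shows that they are at most half as large, with a margin that is just enough to pay for ramification too. Its proof is a descent through the nilpotent orbits of symmetric matrices.

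\medskip\noindent {\bf Case III.}
A repeated eigenvalue of $A$ is also an eigenvalue of each principal submatrix of size $n-1$. This case therefore follows by induction on $n$.

\bigskip\noindent
{\bf Organization.}
Section~\ref{prelim} fixes notation for valuations and forms, and Section~\ref{counting} passes from forms to counts of integral points. Section~\ref{polesec} contains the bound on poles. We prove Theorem~\ref{main2} and Corollary~\ref{main3} in Section~\ref{pf2}, Theorem~\ref{main1} in Section~\ref{pf1}, and Theorem~\ref{main4} in Section~\ref{pf4}. Throughout, $H\geq2$, and implied constants are independent of $H$.

\section{Preliminaries on valuations and differential forms}\label{prelim}

Let $F$ be a finitely generated extension of $\C$ of transcendence degree $r\geq1$, with algebraic closure $\Fb$, and let $\Omega=\Omega_{\Fb/\C}$. By a {\it place} of $F$ we mean a valuation $v:\Fb^\times\to\Q$ whose restriction to $F$ is the order of vanishing along a prime divisor on some smooth projective model of $F$. Its valuation ring $\O\subset\Fb$ is henselian, and its residue field $\O/\fm$ is algebraically closed. Recall that on any subfield $K\subset\Fb$ finitely generated over $\C$, the valuation $v$ is either trivial or a positive multiple of the order of vanishing along a prime divisor on a model of $K$.

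Let $\Lambda\subset\Omega$ be the $\O$-module spanned by all $dx/x$ with $x\in\Fb^\times$. Choose a uniformizer $\varpi\in F$, and units $y_2,\ldots,y_r\in F$ whose residues form a transcendence basis of the residue field over $\C$. Then $\Lambda$ is free with basis $d\varpi/\varpi,dy_2,\ldots,dy_r$. Indeed, these forms span the $dx/x$ with $x\in F^\times$, and their span is unchanged on passing to a uniformizer of a finite extension, because ramification indices are units in $\O$.

For $\alpha\in\bigwedge^j\Omega$, let $v(\alpha)$ be the least valuation of a coordinate of $\alpha$ in a basis of $\bigwedge^j\Lambda$. Then
\begin{equation}\label{basic}
v(\alpha\wedge\beta)\geq v(\alpha)+v(\beta)\qquad\mbox{and}\qquad v(dx)\geq v(x).
\end{equation}
If $\omega$ is an $r$-form defined over $F$, its order of vanishing along the divisor belonging to $v$ is $v(\omega)-1$.

\begin{lemma}\label{regular}
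Let $K\subset\Fb$ be finitely generated of transcendence degree $j$ over $\C$, and suppose that $v(K^\times)=a\Z$ with $a>0$. Then $v(dx_1\wedge\cdots\wedge dx_j)\geq a$ for all $x_1,\ldots,x_j\in K\cap\O$.
\end{lemma}

\begin{proof}
The form is regular along the divisor of $K$ given by $v$. It is therefore an $\O$-multiple of $d\varpi'\wedge dy'_2\wedge\cdots\wedge dy'_j$, where $v(\varpi')=a$ and the $y'_i$ are units. Now apply (\ref{basic}).
\end{proof}

We also need the usual description of tame inertia; compare \cite[\S2]{Bh}. For $\sigma\in S_n$, let $\ind(\sigma)$ be $n$ minus the number of orbits of $\sigma$.

\begin{lemma}\label{inertia}
Let $\lambda_1,\ldots,\lambda_n\in\O$ be distinct elements that $\Gal(\Fb/F)$ permutes through a subgroup of $G\subset S_n$. Put $v_{ij}=v(\lambda_i-\lambda_j)$. Then there is an element $\sigma\in G$, of order $m$ say, with the following properties.
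\begin{enumerate}
\item[{\rm (a)}] The values of $v$ on $F(\lambda_1,\ldots,\lambda_n)^\times$ lie in $\frac1m\Z$.
\item[{\rm (b)}] If $i,j$ lie in the same $l$-cycle of $\sigma$, then $v_{ij}\geq1/l$. Hence the sum of $v_{ij}$ over the pairs $i<j$ that share a cycle is at least $\ind(\sigma)/2$.
\item[{\rm (c)}] If a residue class modulo $\fm$ contains exactly $k$ of the $\lambda_i$, then $v_{ij}\geq1/k$ for any two of them.
\item[{\rm (d)}] We have $v(d\lambda_1\wedge\cdots\wedge d\lambda_n)\geq\ind(\sigma)/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Embed $\Fb$, over $\C$ and compatibly with $v$, in the field of Puiseux series in $\varpi$ over $\O/\fm$, in such a way that $F$ consists of Laurent series. Let $\sigma$ be the permutation induced by the automorphism $\varpi^{1/l}\mapsto e^{2\pi\sqrt{-1}/l}\varpi^{1/l}$. The $\lambda_i$ in an $l$-cycle are conjugate power series in $\varpi^{1/l}$, and have the same constant term. This gives (a) and (b). The indices in (c) form a union of cycles of lengths at most $k$, which gives (c).

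For (d), split a series in an $l$-cycle into $l$ parts, according to the classes of the exponents modulo $1$. These parts and the $l$ conjugates are related by an invertible complex matrix. The valuations of the parts are at least $0,1/l,\ldots,(l-1)/l$, with sum $(l-1)/2$. Now apply (\ref{basic}).
\end{proof}

\section{Results on counting integral points}\label{counting}

We quote the uniform Bombieri--Lang theorem in the form derived from~\cite{Al} by Ben-Porath.

\begin{theorem}[{\cite{Al}, \cite[Proposition~3.6]{BP}}]\label{ubl}
Let $X$ be a geometrically irreducible affine variety over $\Q$, with a finite morphism $z$ over $\Q$ to an affine space. Let $1\leq k<\dim X$, and let $\psi:X\to\A^k$ be a dominant map given by $k$ integral linear forms in the coordinates of $z$. Suppose that the geometric generic fiber of $\psi$ is irreducible and of general type. Then there is a proper closed subset $X'\subset X$ such that the number of rational points of $\psi^{-1}(b)\setminus X'$ is bounded uniformly for $b\in\Z^k$.
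\end{theorem}

Let $Y$ be an irreducible complex affine variety of dimension $r\geq1$, with a finite morphism $x=(x_1,\ldots,x_N):Y\to\A^N$, and let $F=\C(Y)$. For a place $v$ of $F$, define the integer
$$\ell(v)=\max\{0,-v(x_1),\ldots,-v(x_N)\}.$$
For $w\geq0$, we say that a nonzero $\omega\in\bigwedge^r\Omega$ is a {\it form of weight at most $w$} on $Y$ if every place $v$ satisfies
\begin{equation}\label{weight}
v(\omega)\geq1\ \mbox{ if }\ell(v)=0,\qquad v(\omega)\geq-w\,\ell(v)\ \mbox{ if }\ell(v)>0.
\end{equation}
The form $\omega$ need not be defined over $F$. The proof of the next proposition follows the method of slicing with auxiliary variables from~\cite{BP}.

\begin{proposition}\label{count}
Let $V$ be an affine variety over $\Q$ with a finite morphism $x:V\to\A^N$ over $\Q$, and let $S\subset V(\Q)$ satisfy $x(S)\subset\Z^N$. Suppose that every irreducible closed subvariety $Y\subset V_\C$ of positive dimension in which $S\cap Y$ is dense carries a form of weight at most $w$. Then
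$$\#\{y\in S:|x(y)|\leq H\}=O(H^{w+\epsilon}).$$
\end{proposition}

\begin{proof}
We use induction on the dimension of the Zariski closure of $S$, the case of finite $S$ being clear. Let $Y$ be an irreducible component of this closure, of dimension $r\geq1$. It is defined over $\Q$, since its rational points are dense, and it carries a form $\omega$ of weight at most $w$. It suffices to count the points of $S\cap Y$ outside some proper closed subset of $Y$.

Choose integers $k>w+1$ and $q>\max\{k+2,2/\epsilon\}$. Let $p$ be the largest integer with $w+(p+1)/q<k$. Then $p>k$ and $k-p/q\leq w+\epsilon$. Choose a rational number $w'<k$ exceeding both $w+1$ and $w+(p+1)/q$. Let $X=Y\times\A^p$, with coordinates $u_1,\ldots,u_p$ on the second factor, and put
$$z=(x,u_1,\ldots,u_p,u_1^q,\ldots,u_p^q),\qquad \omega'=\omega\wedge du_1\wedge\cdots\wedge du_p.$$
For a place $v$ of $\C(X)$, define $\ell=\ell(v)$ using $z$. We claim that
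\begin{equation}\label{effective}
v(\omega')-1\geq-w'\ell.
\end{equation}

On the algebraic closure of $\C(Y)$, the valuation $v$ is either trivial or a positive integer multiple of a place. In both cases $v(\omega)\geq-w\ell$. If some $v(u_j)$ is negative, then $\ell\geq q$, and every $v(du_j)$ is at least $-\ell/q$; so $v(\omega')-1\geq-(w+(p+1)/q)\ell$. If no $v(u_j)$ is negative and $\ell\geq1$, then $v(\omega')-1\geq-(w+1)\ell$. Finally let $\ell=0$. If $v$ is nontrivial on $\C(Y)$, then $v(\omega')\geq v(\omega)\geq1$ by (\ref{weight}). If it is trivial there, then $\omega$ is a unit times $dy_1\wedge\cdots\wedge dy_r$ with $y_i\in\C(Y)\subset\O$, and $v(\omega')\geq1$ by Lemma~\ref{regular}. This proves (\ref{effective}).

Let $\widetilde X$ be a smooth projective model of $X$ on which $z$ extends to a morphism to $\P^{N+2p}$, and let $L$ be the pullback of the hyperplane at infinity. The multiplicity of $L$ along the divisor belonging to $v$ is $\ell(v)$. The tensor product of the conjugates of $\omega'$ over $\C(X)$ is a rational pluricanonical form on $\widetilde X$. By (\ref{effective}), its divisor shows that a positive multiple of $K_{\widetilde X}+w'L$ is effective.

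The morphism $z$ is generically finite, and $k<r+p$. By Bertini's theorem, the preimage $\Sigma\subset\widetilde X$ of a general linear space of codimension $k$ is therefore smooth and irreducible, and $L|_\Sigma$ is big. By adjunction,
$$K_\Sigma=(K_{\widetilde X}+w'L)|_\Sigma+(k-w')L|_\Sigma$$
is big as well. Thus, for a general choice of $k$ integral linear forms $\psi$ in $z$, the fibers of $\psi:X\to\A^k$ over a dense open set are irreducible and of general type. The same then holds for the geometric generic fiber.

Let $X'$ be given by Theorem~\ref{ubl}. Each linear form takes $O(H)$ values on the pairs $(y,u)\in(S\cap Y)\times\Z^p$ with $|x(y)|\leq H$ and $|u|\leq H^{1/q}$. Hence only $O(H^k)$ of these pairs lie outside $X'$. Now $X'$ lies in the zero set of a nonzero element of $\C[Y][u_1,\ldots,u_p]$. Let $Y'\subsetneq Y$ be the zero set of one of its nonzero coefficients. For $y\notin Y'$ and large $H$, there are $\gg H^{p/q}$ choices of $u$ with $(y,u)\notin X'$, uniformly in $y$. So the number of $y\notin Y'$ being counted is $O(H^{k-p/q})=O(H^{w+\epsilon})$.
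\end{proof}

\section{Poles arising from the eigenvectors of a symmetric matrix}\label{polesec}

Fix $F$ and a place $v$ as in Section~\ref{prelim}. Let $A$ be a symmetric $n\times n$ matrix over $\Fb$ with distinct eigenvalues $\lambda_1,\ldots,\lambda_n$. Then $A=PDP^{-1}$ with $P$ orthogonal and $D$ diagonal. Define
$$\eta=\eta(A)=dP\cdot P^{-1},$$
a skew-symmetric matrix with entries in $\Omega$. Since $P$ is unique up to a constant signed permutation matrix on the right, $\eta$ depends only on $A$. In particular, it is defined over $F$ if $A$ is. It is unchanged when $A$ is multiplied by a nonzero scalar or translated by a scalar matrix. For orthogonal $\gamma$ we have
\begin{equation}\label{eta}
dA=[\eta,A]+P\,dD\,P^{-1},\qquad \eta(\gamma A\gamma^{-1})=\gamma\,\eta(A)\gamma^{-1}+d\gamma\cdot\gamma^{-1}.
\end{equation}
Because the columns of $P$ are orthonormal, we also have
\begin{equation}\label{proj}
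\eta=\sum_i d\Pi_i\cdot\Pi_i,\qquad\mbox{where }\ \Pi_i=\prod_{j\neq i}\frac{A-\lambda_j}{\lambda_i-\lambda_j}.
\end{equation}

We measure the poles of $\eta$ modulo a subspace $W\subset\Omega$. The image $\Lambda'$ of $\Lambda$ in $\Omega'=\Omega/W$ is finitely generated and torsion-free, hence free. It defines an order function $v'$ on the exterior powers of $\Omega'$, which again satisfies (\ref{basic}). For a finite list $B$ of elements of $\Omega'$, put
$$\pol(B)=-\min\{v'(\beta_1\wedge\cdots\wedge\beta_j):j\geq0,\ \beta_1,\ldots,\beta_j\in B\}\geq0.$$
The following rules are immediate from (\ref{basic}).
\begin{enumerate}
\item[(P1)] If $B_1$ lies in the $\O$-span of $B_2$ and $\Lambda'$, then $\pol(B_1)\leq\pol(B_2)$.
\item[(P2)] We have $\pol(B_1\cup B_2)\leq\pol(B_1)+\pol(B_2)$.
\item[(P3)] Dividing one member of $B$ by $0\neq c\in\O$ increases $\pol(B)$ by at most $v(c)$.
\end{enumerate}
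Let $\mu(A)$ be the value of $\pol$ on the list of entries of $\eta(A)$.

Let $a_k$ be the sum of the first $k$ terms of the sequence $0,1,1,2,2,2,3,\ldots$, in which each $j\geq0$ occurs $j+1$ times, and put
$$\kappa_k=\frac12\left(\binom k2-a_k\right).$$
For $t>0$, let $\mathcal P_t$ be the partition of $\{1,\ldots,n\}$ in which $i$ and $j$ lie in the same part when $v(\lambda_i-\lambda_j)\geq t$.

\begin{proposition}\label{poles}
Suppose that $A$ has entries in $\O$, and that $W$ contains the differentials of all ratios of nonzero differences of eigenvalues of $A$. Then
$$\mu(A)\leq\int_0^\infty\sum_{C\in\mathcal P_t}\kappa_{|C|}\,dt.$$
\end{proposition}

The argument is modelled on Harish-Chandra's descent for orbital integrals. It uses the $\mathfrak{sl}_2$-triples of Kostant and Rallis~\cite{KR} and the transverse slices of Slodowy~\cite{Slodowy}.

\medskip
\begin{proof}
We use induction on $n$. If $n=1$, then $\eta=0$. Let $n\geq2$, and write $\bar A$ for the reduction of $A$ modulo $\fm$. By (\ref{eta}) and (P1), conjugation by an orthogonal matrix over $\O$ does not change $\mu(A)$.

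Suppose first that $\bar A$ has at least two distinct eigenvalues. Then $\O^n$ is an orthogonal direct sum of $A$-stable submodules, one for each eigenvalue of $\bar A$. Each summand has an orthonormal basis, since $2$ is a unit and all units are squares. So we may take $A$ to be block diagonal. Then $\eta$ is block diagonal too, and the bound follows from (P2) and the induction hypothesis.

Otherwise, after subtracting a scalar, we may assume that $\tr A=0$ and that $\bar A$ is nilpotent. We treat this case by downward induction on the dimension of the ${\rm GL}_n$-conjugacy class of $\bar A$.

\smallskip
{\it Step 1: passing to a slice.} Let $n_1\geq n_2\geq\cdots$ be the sizes of the Jordan blocks of $\bar A$. Let $\fp$ and $\fk$ be the spaces of complex symmetric and skew-symmetric $n\times n$ matrices. Every irreducible representation of $\mathfrak{sl}_2=\langle e,h,f\rangle$ has a nondegenerate symmetric bilinear form, pairing opposite weights, for which $e$ and $f$ are self-adjoint. Identify $\C^n$ with the orthogonal sum of such representations $V_i$ of dimensions $n_i$. This gives a triple with $e,f\in\fp$ and $h=[e,f]\in\fk$. Write $\fk^e$ and $\fp^f$ for the centralizers of $e$ and $f$. The representation theory of $\mathfrak{sl}_2$ gives decompositions
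\begin{equation}\label{decomp}
\fk=\fk^e\oplus[f,\fp],\qquad \fp=\fp^f\oplus[e,\fk],
\end{equation}
graded by the weights of $\ad h$, and $\ad e$ maps $[f,\fp]$ isomorphically onto $[e,\fk]$. The weights on $\fk^e$ are $\geq0$, and those on $\fp^f$ are $\leq0$.

Similar symmetric matrices over the algebraically closed field $\O/\fm$ are orthogonally similar, and orthogonal matrices lift to $\O$. So we may assume that $\bar A=e$. By (\ref{decomp}), the map ${\rm SO}_n\times\fp^f\to\fp$ given by $(\gamma,y)\mapsto\gamma(e+y)\gamma^{-1}$ is smooth at $(1,0)$. By Hensel's lemma, we may therefore assume that
$$A=e+\sum_{j\geq0}y_j,\qquad y_j\in\fp^f\otimes\fm,\quad [h,y_j]=-jy_j.$$
Not all $y_j$ vanish, as $A$ has distinct eigenvalues. Write $v(y_j)$ for the least valuation of an entry of $y_j$, and choose $c\in\fm$ with $v(c)=\min_j v(y_j)/(j+2)$. The matrix $\gamma=c^h$ is orthogonal, and
$$A_1=c^{-2}\gamma A\gamma^{-1}=e+\sum_{j\geq0}c^{-j-2}y_j$$
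has trace zero and entries in $\O$. Its reduction $\bar A_1$ lies in the Slodowy slice at $e$, and differs from $e$. The slice contracts to $e$ and meets the conjugacy class of $e$ in no other point \cite[\S7.4]{Slodowy}. Hence either $\bar A_1$ has two distinct eigenvalues, or it is nilpotent with a conjugacy class of larger dimension. In both cases the proposition holds for $A_1$.

The eigenvalues of $A$ are $c^2$ times those of $A_1$. So the integral for $A$ exceeds that for $A_1$ by $2v(c)\kappa_n$, and it remains to prove that
\begin{equation}\label{step}
\mu(A)\leq\mu(A_1)+2v(c)\kappa_n.
\end{equation}

\smallskip
{\it Step 2: only the $\fk^e$-component of $\eta$ matters.} Since $\tr A=0$, every $\lambda_i$ is a linear combination of differences of eigenvalues. The hypothesis on $W$ therefore gives $dD=\xi D$ in $\Omega'$, where $\xi=d(\lambda_1-\lambda_2)/(\lambda_1-\lambda_2)\in\Lambda'$. By (\ref{eta}), the matrix $[\eta,A]=dA-\xi A$ has entries in $\Lambda'$.

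Write $\eta=\eta'+\eta''$ according to $\fk=\fk^e\oplus[f,\fp]$. Consider the map
$$[f,\fp]\otimes\O\longrightarrow(\fp/\fp^f)\otimes\O,\qquad \zeta\longmapsto[\zeta,A].$$
It is the sum of an isomorphism that raises weights by $2$, coming from $e$, and maps that do not raise weights, coming from the $y_j$. It is thus invertible over $\O$. As $[\eta'',A]=[\eta,A]-[\eta',A]$, the entries of $\eta''$ lie in the $\O$-span of $\Lambda'$ and the entries of $\eta'$. By (P1), $\mu(A)$ is the value of $\pol$ on the coordinates of $\eta'(A)$ in a basis of $\fk^e$ consisting of weight vectors. The same argument applies to $A_1$.

Now $d\gamma\cdot\gamma^{-1}=h\,dc/c$ and $h\in[f,\fp]$, so (\ref{eta}) gives $\eta'(A_1)=\gamma\,\eta'(A)\gamma^{-1}$. Each coordinate of weight $j$ of $\eta'(A)$ is therefore $c^{-j}$ times that of $\eta'(A_1)$. By (P3),
$$\mu(A)\leq\mu(A_1)+v(c)\tr(\ad h\,|\,\fk^e).$$

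\smallskip
{\it Step 3: computing the trace.} An endomorphism of $V_i$ that commutes with $e$ is a polynomial in $e$, and so is symmetric. Hence $\fk^e\cong\bigoplus_{i<j}\Hom(V_j,V_i)^e$. By the Clebsch--Gordan formula, the weights on this summand are $n_i+n_j-2-2b$ for $0\leq b<n_j$. Thus
$$\tr(\ad h\,|\,\fk^e)=\sum_{i<j}n_j(n_i-1).$$
This is the number of pairs of boxes in the Young diagram of $(n_1,n_2,\ldots)$ that share neither a row nor a column. Number the rows and columns from $0$. The box in position $(b,b')$ has $b+b'$ boxes directly above it or to its left, and at most $j+1$ boxes have $b+b'=j$. So at least $a_n$ pairs do share a row or a column. The trace is therefore at most $\binom n2-a_n=2\kappa_n$, which proves (\ref{step}).
\end{proof}

\begin{corollary}\label{mubounds}
In Proposition~$\ref{poles}$, suppose also that $A$ and $W$ are defined over $F$. Put $v_{ij}=v(\lambda_i-\lambda_j)$ and $\tau=\sum_{i<j}v_{ij}$. Then $\mu=\mu(A)$ is an integer, and:
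\begin{enumerate}
\item[{\rm (a)}] $\mu\leq\tau/6$ if $n\leq4$, and $\mu\leq\tau/4$ if $n\leq8$;
\item[{\rm (b)}] if $\mu\geq1$, then $\tau\geq2\mu+2$;
\item[{\rm (c)}] if $\{1,\ldots,n\}$ is split into two parts, then $\mu$ is at most the sum of $v_{ij}$ over the pairs $i<j$ lying in the same part.
\end{enumerate}
\end{corollary}

\begin{proof}
A basis of $\Lambda'$ can be chosen among the images of $d\varpi/\varpi,dy_2,\ldots,dy_r$. This basis and $\eta$ are defined over $F$, so $\mu\in\Z$. Also $2\tau\in\Z$, as it is the valuation of the discriminant of $\chi_A$. Note that
$$\tau=\int_0^\infty\sum_{C\in\mathcal P_t}\binom{|C|}2\,dt.$$
For $k=1,\ldots,8$, the values of $2\kappa_k$ are $0,0,1,2,4,7,10,14$. Hence $\kappa_k\leq\frac16\binom k2$ for $k\leq4$, and $\kappa_k\leq\frac14\binom k2$ for $k\leq8$. This proves (a).

Let $k$ be the largest number of eigenvalues in one residue class. If $k\leq8$, the same inequalities give $\tau\geq4\mu$, which implies (b). If $k\geq9$, then $a_k\geq2k-4>3k/2$. By Lemma~\ref{inertia}(c), the partition $\mathcal P_t$ has a part of size $k$ for $0<t\leq1/k$. Therefore
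$$\tau-2\mu\geq\int_0^\infty\sum_{C\in\mathcal P_t}a_{|C|}\,dt\geq\frac{a_k}k>\frac32.$$
Since $\tau-2\mu\in\frac12\Z$, this proves (b).

Finally, if $k=b+b'\geq2$, then $a_k\geq k/2$, and so $\kappa_k\leq k(k-2)/4\leq\binom b2+\binom{b'}2$. Summing over the parts of $\mathcal P_t$ and integrating gives (c).
\end{proof}

\section{Proof of Theorem~\ref{main2} and Corollary~\ref{main3}}\label{pf2}

Fix $G\subset S_n$. Consider the affine variety over $\Q$ of tuples $(A,\lambda_1,\ldots,\lambda_n)$ with $A$ symmetric and $\chi_A(x)=\prod(x-\lambda_i)$, and let $V_G$ be its quotient by $G$. The entries of $A$ define a finite morphism $V_G\to\A^N$. Every matrix counted by $E_n(G,H)$ lifts to a rational point of $V_G$.

Let $Y$ be an irreducible closed complex subvariety of $V_G$, of dimension $r\geq1$, on which the discriminant of $\chi_A$ does not vanish identically. Its generic point gives a symmetric matrix $A$ over $F=\C(Y)$, with distinct eigenvalues $\lambda_i\in\Fb$ that $\Gal(\Fb/F)$ permutes through a subgroup of $G$. Let $s\leq n$ be the transcendence degree of $\C(\lambda_1,\ldots,\lambda_n)$.

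Let $T$ be the set of pairs $i<j$ with $(ij)\in G$. For rational $\theta\in[0,1]$, put
$$\Phi_\theta=\prod_{(i,j)\in T}(\lambda_i-\lambda_j)\prod_{i<j,\ (i,j)\notin T}(\lambda_i-\lambda_j)^\theta,$$
with any choice of roots in $\Fb$. This expression is homogeneous in the $\lambda_i$, of degree $\binom n2-(1-\theta)\nu(G)$. We consider the following pairs $(G,\Phi)$:
\begin{enumerate}
\item[(i)] any $G$, with $\Phi=\Phi_{2/3}$;
\item[(ii)] $G$ as in Theorem~\ref{main2}(ii), with $\Phi=\Phi_{1/2}$;
\item[(iii)] $G=S_k\times S_{n-k}$, with $\Phi=\Phi_{1/3}$;
\item[(iv)] $G=A_n$ for $n=3$ or $4$, with $\Phi=\Phi_{1/2}\,Q_n^{1/6}$;
\item[(v)] $G=D_4\subset S_4$, the stabilizer of the partition $\{1,2\}\cup\{3,4\}$, with $\Phi=\Phi_{1/3}\,U^{1/3}$.
\end{enumerate}
Here $U=\lambda_1+\lambda_2-\lambda_3-\lambda_4$, and
$$Q_3=\sum_{i<j}(\lambda_i-\lambda_j)^2,\qquad Q_4=\sum(\lambda_i-\lambda_j)^2(\lambda_k-\lambda_l)^2,$$
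the last sum being over the three ways to split $\{1,2,3,4\}$ into two pairs. Cases (iv) and (v), and part (b) of the next proposition, are needed only for Theorems~\ref{main1} and~\ref{main4}.

\begin{proposition}\label{forms}
{\rm (a)} If $(G,\Phi)$ is one of the pairs {\rm (i)--(v)} and $\Phi\neq0$, then $Y$ carries a form of weight at most $s+\deg\Phi$.

{\rm (b)} Let $\rho=1/6$ if $n\leq4$, and $\rho=1/4$ if $n=5$ or $6$. If $s=n\leq6$, then $Y$ carries a form of weight at most $N-(1-\rho)\nu(G)$.
\end{proposition}

\begin{proof}
In part (b), put $\Phi=\Phi_\rho$. The asserted weight is then $s+\deg\Phi$ in both parts.

Let $W\subset\Omega$ be the span of the $d\lambda_i$. It is also spanned by the differentials of the coefficients of $\chi_A$, so it is defined over $F$. Let $\alpha$ be the wedge product of $s$ of the $d\lambda_i$ that form a basis of $W$. The entries of $dA$ span $\Omega$. So by (\ref{eta}) there is a wedge product $\beta$ of $r-s$ entries of $\eta(A)$ with $\alpha\wedge\beta\neq0$. We show that
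$$\omega=\Phi\cdot\alpha\wedge\beta$$
has the required weight.

Fix a place $v$, and let $\ell=\ell(v)$. The matrix $\varpi^\ell A$ has entries in $F\cap\O$, and has the same $\eta$ as $A$. Apply Lemma~\ref{inertia} and Corollary~\ref{mubounds} to $\varpi^\ell A$, and let $\sigma$, $m$, $v_{ij}$, $\tau$ and $\mu$ be the resulting quantities. Put $\tau_T=\sum_{(i,j)\in T}v_{ij}$. Let
$$\phi=v(\Phi)+\ell\deg\Phi$$
be the valuation of $\Phi$ evaluated at the eigenvalues of $\varpi^\ell A$. If $\theta$ is the exponent used in $\Phi$, then
\begin{equation}\label{phi}
\phi\geq\theta\tau+(1-\theta)\tau_T\geq\tau_T.
\end{equation}
Since $\Lambda\cap W$ is a direct summand of $\Lambda$ with quotient $\Lambda'$, we have
\begin{equation}\label{split}
v(\alpha\wedge\beta)=v(\alpha)+v'(\beta)\geq v(\alpha)-\mu.
\end{equation}

\smallskip
{\it Part} (a). We first prove that
\begin{equation}\label{key}
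\phi\geq\mu+1-\frac1m.
\end{equation}
Suppose that $\mu\geq1$, so that $\tau\geq2\mu+2$ by Corollary~\ref{mubounds}(b). If $\theta\geq1/2$, then $\phi\geq\tau/2\geq\mu+1$. In cases (iii) and (v), Corollary~\ref{mubounds}(c) gives $\tau_T\geq\mu$, and so $\phi\geq(4\mu+2)/3\geq\mu+1$.

Now suppose that $\mu=0$. We need $\phi\geq1-1/m$, and will use Lemma~\ref{inertia}(b) repeatedly. If $\sigma=1$ there is nothing to prove. If $\sigma$ is a transposition, then $\phi\geq\tau_T\geq1/2$. So let $\ind(\sigma)\geq2$.

In case (iii), each cycle of $\sigma$ lies within one orbit of $G$, and $\phi\geq\tau_T\geq\ind(\sigma)/2\geq1$.

In cases (i), (ii) and (iv), we have $\phi\geq\tau/2\geq\ind(\sigma)/4$. This is at least $1-1/m$ unless $\sigma$ is a $3$-cycle, or the product of a $3$-cycle and a disjoint transposition. For these two types, case (i) gives $\phi\geq\ind(\sigma)/3$, which is $2/3$ or $1$ respectively. In case (ii), the $3$-cycle is a power of $\sigma$, so its three pairs lie in $T$ and $\phi\geq\tau_T\geq1$. In case (iv), $\sigma$ is a $3$-cycle, so three eigenvalues of $\varpi^\ell A$ are congruent modulo $\fm$. The value of $Q_n$ at the eigenvalues then lies in $F\cap\fm$, and $\phi\geq1/2+1/6=2/3$.

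In case (v), if $\sigma=(12)(34)$, then $\phi\geq\tau_T\geq1$. If $\sigma=(13)(24)$ or $(14)(23)$, then $\tau\geq1$ and the value of $U$ has valuation at least $1/2$; so $\phi\geq1/3+1/6=1/2$. If $\sigma$ is a $4$-cycle, then $\tau\geq3/2$ and $\tau_T\geq1/2$; so $\phi\geq5/6$. This completes the proof of (\ref{key}).

We now check (\ref{weight}). If $\ell>0$, then $v(\alpha)\geq-s\ell$ by (\ref{basic}). As $\phi\geq\mu$, (\ref{split}) gives $v(\omega)\geq-(s+\deg\Phi)\ell$. If $\ell=0$ and $\tau=0$, then $m=1$. By (\ref{proj}), $\alpha\wedge\beta$ is an $\O$-linear combination of forms $dx_1\wedge\cdots\wedge dx_r$ with $x_i\in F(\lambda_1,\ldots,\lambda_n)\cap\O$, and Lemma~\ref{regular} gives $v(\omega)\geq1$. If $\ell=0$ and $\tau>0$, then $v$ is nontrivial on $\C(\lambda_1,\ldots,\lambda_n)$. Lemmas~\ref{regular} and~\ref{inertia}(a) give $v(\alpha)\geq1/m$, and then (\ref{split}) and (\ref{key}) give $v(\omega)\geq1$.

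\smallskip
{\it Part} (b). By (\ref{phi}) and Corollary~\ref{mubounds}(a), we have $\phi\geq\rho\tau\geq\mu$. This settles the places with $\ell>0$ or $\tau=0$, exactly as above. At the remaining places we need $v(\alpha)+\phi\geq\mu+1$, where now $\alpha=d\lambda_1\wedge\cdots\wedge d\lambda_n$. As before $v(\alpha)\geq1/m$, and Lemma~\ref{inertia}(d) gives $v(\alpha)\geq\ind(\sigma)/2$. Hence $v(\alpha)\geq1$, which suffices, unless $\sigma$ is a transposition.

So let $\sigma$ be a transposition. If $\mu=0$, then $v(\alpha)+\phi\geq1/2+\tau_T\geq1$. If $\mu\geq1$, then some three eigenvalues $\lambda_i,\lambda_j,\lambda_k$ are congruent modulo $\fm$, because $\kappa_1=\kappa_2=0$. Both $\lambda_j-\lambda_i$ and $\lambda_k-\lambda_i$ have valuation at least $1/2$. Substituting their differentials for $d\lambda_j$ and $d\lambda_k$ does not change $\alpha$, so again $v(\alpha)\geq1$.
\end{proof}

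\noindent{\bf Proof of Theorem~\ref{main2}:}
Let $S$ be the set of rational points of $V_G$ that lie over integer matrices with distinct eigenvalues. In cases (i)--(iii) we always have $\Phi\neq0$, and $s+\deg\Phi\leq N-(1-\theta)\nu(G)$. The theorem follows from Propositions~\ref{forms}(a) and~\ref{count}. $\Box$

\bigskip
\noindent{\bf Proof of Corollary~\ref{main3}:}
By Jordan's theorem \cite[Theorem~3.3A]{DM}, a primitive group other than $S_n$ contains no transposition, so that $\nu(G)=\binom n2$. If it is not $A_n$, it contains no $3$-cycle either. Parts (a) and (b) thus follow from parts (i) and (ii) of Theorem~\ref{main2}.

For (c), we may enlarge $G$ to $S_k\wr S_{n/k}$ with $2\leq k\leq n/2$. An element that moves a block moves at least four letters, so every $3$-cycle in this group is supported in one block. Theorem~\ref{main2}(ii) then applies, with $\nu(G)=n(n-k)/2\geq n^2/4$. $\Box$

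\section{Proof of Theorem~\ref{main1}}\label{pf1}

Put $R=N-n+1$. Each matrix counted by $E_n(H)$ falls under at least one of the following cases.

\subsection*{Case I: $A$ has a simple integer eigenvalue}

Give $\R^n$ the Euclidean norm $\|\cdot\|$, and the real symmetric matrices the inner product $\tr(AB)$. For a unit vector $\xi$, let $J(\xi)$ be the $R$-dimensional volume of the set of real symmetric $A$ with $|A|\leq1$ and $A\xi\in\R\xi$. Put
\begin{equation}\label{cn}
c_n=\frac{n-1}{4\zeta(n)}\,2^{-(n-1)(n-2)/4}\int_{S^{n-1}}J(\xi)\,d\xi.
\end{equation}
Let $P_n(H)$ be the number of pairs $(A,\lambda)$, where $A$ is a symmetric integer matrix with $|A|\leq H$ and $\lambda\in\Z$ is a simple eigenvalue of $A$. The following is a variant of the theorem of Eskin and Katznelson~\cite{EK}, who treat the eigenvalue $0$.

\begin{proposition}\label{inteig}
If $n\neq3$, then $P_n(H)=c_nH^R\log H+O(H^R)$. If $n=3$, then $P_n(H)\asymp H^R\log H$.
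\end{proposition}

\begin{proof}
Each pair determines a primitive eigenvector $u\in\Z^n$, up to sign. The lattice $u^\perp\cap\Z^n$ has covolume $\|u\|$. Choose a reduced basis of it, so that $\|b_1\|\leq\cdots\leq\|b_{n-1}\|$ and $\prod\|b_i\|\asymp\|u\|$. This basis extends to a basis of $\Z^n$. The symmetric integer matrices with eigenvector $u$ are therefore
$$A=\lambda I+\sum_{i,j}x_{ij}\,b_ib_j^{T},\qquad \lambda\in\Z,\quad x_{ij}=x_{ji}\in\Z,$$
and $\lambda$ is simple exactly when $\det(x_{ij})\neq0$. The matrices with $\lambda=0$ form a lattice of covolume $2^{(n-1)(n-2)/4}\|u\|^n$, and $I$ is at distance $1$ from its span. So the whole lattice, of rank $R$, has this same covolume. The product of the lengths of its evident basis vectors has the same order of magnitude, whence
\begin{equation}\label{size}
|A|\asymp|\lambda|+\sum_{i,j}|x_{ij}|\,\|b_i\|\,\|b_j\|.
\end{equation}

Define the {\it type} $t\in\Z^{n-1}$ of $u$ by $2^{t_i-1}<\|b_i\|/\sqrt H\leq2^{t_i}$, and put $\delta(t)=\sum_{i<j}(t_j-t_i)$. We claim that
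\begin{equation}\label{types}
\sum_{u\ {\rm of\ type}\ t}\|u\|^{-n}\ll2^{-\delta(t)}.
\end{equation}
Indeed, the class of $b_j$ modulo $b_1,\ldots,b_{j-1}$ contains $\gg\prod_{i<j}2^{t_j-t_i}$ vectors of length $O(2^{t_j}\sqrt H)$. Once the lattice spanned by $b_1,\ldots,b_{j-1}$ is known, there are thus $O\bigl((2^{t_j}\sqrt H)^n\prod_{i<j}2^{t_i-t_j}\bigr)$ choices for this class. Multiplying over $j$ gives (\ref{types}).

Suppose first that $t_{n-1}\leq0$. Then all basis vectors of our lattice of matrices have length $O(4^{t_{n-1}}H)$, so the number of its points with $|A|\leq H$ is
$$\frac{H^R}{\|u\|^n}\left(2^{-(n-1)(n-2)/4}J(u/\|u\|)+O(4^{t_{n-1}})\right).$$
By (\ref{size}), the points with $\det(x_{ij})=0$ are absorbed by the error term. By (\ref{types}), the error terms add up to $O(H^R)$. All these $u$ satisfy $\|u\|\leq H^{(n-1)/2}$. The other $u$ with $\|u\|\leq H^{(n-1)/2}$ have $t_{n-1}>0$ and $t_1\leq O(1)$, so the sum of $\|u\|^{-n}$ over them is $O(1)$ by (\ref{types}). The function $J$ is Lipschitz, since a small rotation moves the cube $|A|\leq1$ between two nearby dilates of itself. Comparison with an integral and M\"obius inversion therefore give
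$$\sum_{\substack{u\ {\rm primitive}\\ \|u\|\leq H^{(n-1)/2}}}\frac{J(u/\|u\|)}{\|u\|^n}=\frac{(n-1)\log H}{2\zeta(n)}\int_{S^{n-1}}J(\xi)\,d\xi+O(1).$$
After identifying $u$ with $-u$, the types with $t_{n-1}\leq0$ contribute $c_nH^R\log H+O(H^R)$.

Now suppose that $t_{n-1}>0$. If $\det(x_{ij})\neq0$, then for each $i$ there is a nonzero entry $x_{i'j'}$ with $i'\geq i$ and $j'\geq n-i$. By (\ref{size}), only types with
\begin{equation}\label{anti}
t_i+t_{n-i}\leq O(1)\qquad(1\leq i\leq n-1)
\end{equation}
can contribute. By (\ref{size}) and (\ref{types}), such a type contributes $O(H^R2^{\Psi(t)})$, where
$$\Psi(t)=\sum_{i\leq j}\max\{0,t_i+t_j\}-\delta(t).$$
If $n=2$, there are only $O(1)$ such types. If $n=3$, then $\Psi(t)=t_1+t_2+O(1)$ and $0<t_2\ll\log H$, so the total is $O(H^R\log H)$.

Let $n\geq4$. By (\ref{anti}), the terms of the sum with $i+j\leq n$ are $O(1)$. A term with $i+j>n$ is at most $t_j-t_{n-i}+O(1)$. These differences are distinct terms of $\delta(t)$, and $t_{n-2}-t_1$ is not among them. Hence $\Psi(t)\leq t_1-t_{n-2}+O(1)$. Using the bound $t_i-t_{n-j}+O(1)$ instead gives $\Psi(t)\leq t_2-t_{n-1}+O(1)$. As $t_2\leq t_{n-2}$, averaging yields
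$$\Psi(t)\leq-\tfrac12(t_{n-1}-t_1)+O(1).$$
Since $t_1\leq O(1)$ and $t_{n-1}>0$, the sum of $2^{\Psi(t)}$ over these types is $O(1)$.
\end{proof}

\subsection*{Case II: the eigenvalues of $A$ are distinct and irrational}

Here $G_A$ fixes no letter, and $n\geq3$. So $G_A$ lies in a group $G$ of one of three kinds: a product $S_k\times S_{n-k}$ with $2\leq k\leq n/2$; a wreath product $S_k\wr S_{n/k}$ with $2\leq k\leq n/2$; or a primitive group other than $S_n$. When $n=4$, call $A$ {\it balanced} if the sum of two of its eigenvalues equals the sum of the other two.

\begin{proposition}\label{nofixed}
For each such $G$ we have $E_n(G,H)=O(H^{R-1/6+\epsilon})$, provided that balanced matrices are left out when $G=S_2\wr S_2=D_4$.
\end{proposition}

\begin{proof}
We must save $n-5/6$ from the trivial exponent $N$. For $n\geq7$, Theorem~\ref{main2} and Corollary~\ref{main3} save at least $4(n-2)/3$, $n^2/8$ and $n(n-1)/6$ for the three kinds of group. This is enough, as the second kind does not occur for $n=7$.

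For $n\leq6$ we apply Proposition~\ref{count} to the set $S\subset V_G(\Q)$ of lifts of the matrices to be counted, of all heights. Any subvariety $Y$ that we must consider contains a point of $S$. Hence $U\neq0$ in case (v). In case (iv) we have $Q_n\neq0$, because $Q_n$ is positive at distinct real numbers. So Proposition~\ref{forms}(a) applies when $s\leq n-1$, and Proposition~\ref{forms}(b) when $s=n$. The resulting savings are at least those in the table.
$$\begin{array}{c|c|c|c|c|c}
n&G&\nu(G)&\mbox{case}&\mbox{saving if }s<n&\mbox{saving if }s=n\\ \hline
3&A_3&3&{\rm (iv)}&13/6&5/2\\
4&S_2\times S_2&4&{\rm (iii)}&11/3&10/3\\
4&D_4&4&{\rm (v)}&10/3&10/3\\
4&A_4&6&{\rm (iv)}&10/3&5\\
5&S_2\times S_3&6&{\rm (iii)}&5&9/2\\
5&\mbox{primitive}&10&{\rm (i)}&13/3&15/2\\
6&S_k\times S_{6-k}&\geq8&{\rm (iii)}&19/3&6\\
6&S_k\wr S_{6/k}&\geq9&{\rm (ii)}&11/2&27/4\\
6&\mbox{primitive}&15&{\rm (i)}&6&45/4
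\end{array}$$
Each saving is at least $n-5/6$.
\end{proof}

\begin{lemma}\label{balanced}
The number of balanced symmetric $4\times4$ integer matrices with $|A|\leq H$ is $\asymp H^7\log H$.
\end{lemma}

\begin{proof}
Identify $\R^4$ with the quaternions, with basis $1,i_1,i_2,i_3$. For $1\leq a,b\leq3$, let $B_{ab}$ be the matrix of $x\mapsto i_axi_b$. These nine matrices are symmetric and integral, and together with $I$ they form an orthogonal basis of the symmetric matrices. Let $M(A)$ be the $3\times3$ matrix with entries $\tr(AB_{ab})$. Then $A\mapsto(\tr A,M(A))$ identifies the symmetric integer matrices with a lattice between $4\Z^{10}$ and $\Z^{10}$.

Every element of ${\rm SO}_4(\R)$ has the form $x\mapsto pxq$ for unit quaternions $p,q$. Conjugating $A$ by it multiplies $M(A)$ on each side by an element of ${\rm SO}_3(\R)$. Evaluating on diagonal matrices, we find that
$$\det M(A)=-(\lambda_1+\lambda_2-\lambda_3-\lambda_4)(\lambda_1-\lambda_2+\lambda_3-\lambda_4)(\lambda_1-\lambda_2-\lambda_3+\lambda_4).$$
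So $A$ is balanced exactly when $M(A)$ is singular. By Katznelson's theorem~\cite{Katz}, there are $\asymp H^6\log H$ singular $3\times3$ integer matrices with entries in $[-H,H]$. The trace contributes a further factor $H$.
\end{proof}

\subsection*{Case III: $A$ has a repeated eigenvalue}

Let $Z_n(H)$ be the number of such $A$ with $|A|\leq H$. Clearly $Z_2(H)=O(H)$. For $n\geq3$, we claim that
\begin{equation}\label{repeated}
Z_n(H)\ll H^{n-2}E_{n-1}(H).
\end{equation}
Let $\lambda$ be a repeated eigenvalue; its degree over $\Q$ is at most $n/2<n-1$. After permuting coordinates, we may assume that it has a real eigenvector $(y,1)$. Write
$$A=\begin{pmatrix}A'&b\\ b^T&a\end{pmatrix}.$$
Since $\lambda$ is repeated, it also has an eigenvector with last coordinate $0$, and so it is an eigenvalue of $A'$. Hence $\chi_{A'}$ is reducible, and there are $O(E_{n-1}(H))$ choices for $(A',\lambda)$. The vector $b=-(A'-\lambda)y$ lies in the image of $A'-\lambda$, a proper subspace of $\R^{n-1}$, which leaves $O(H^{n-2})$ choices for $b$. Finally, $b$ determines $y$ modulo the kernel of $A'-\lambda$, and this kernel is orthogonal to $b$. So $a=\lambda-b^Ty$ is determined, which proves (\ref{repeated}).

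\subsection*{Conclusion}

We have $E_n(H)\geq P_n(H)/n\gg H^R\log H$. We prove the matching upper bound by induction on $n$. Case I contributes $O(H^R\log H)$ by Proposition~\ref{inteig}, and so does Case II, by Proposition~\ref{nofixed} and Lemma~\ref{balanced}. For Case III, the bound for $E_{n-1}(H)$ and (\ref{repeated}) give
\begin{equation}\label{Zbound}
Z_n(H)=O(H^{R-1}\log H),
\end{equation}
which also holds for $n=2$. Thus $E_n(H)\asymp H^R\log H$ for all $n\geq2$.

Now let $n\geq5$. A matrix with distinct eigenvalues, two of which are integers, is counted by $E_n(S_2\times S_{n-2},H)$. By Proposition~\ref{nofixed} and (\ref{Zbound}), all but $O(H^{R-1/6+\epsilon})$ of the matrices counted by $E_n(H)$ therefore have distinct eigenvalues, exactly one of which is an integer. Hence
$$E_n(H)=P_n(H)+O(H^{R-1/6+\epsilon})=c_nH^R\log H+O(H^R).$$
This proves Theorem~\ref{main1}. $\Box$

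\section{Proof of Theorem~\ref{main4}}\label{pf4}

A matrix counted by $E_n(H)$ that has no integer eigenvalue falls under Case II or Case III. For $n\neq4$, the theorem thus follows from Proposition~\ref{nofixed} and (\ref{Zbound}).

Let $n=4$. If $A$ is balanced and has distinct eigenvalues, then $\lambda\mapsto\frac12\tr A-\lambda$ permutes the eigenvalues as a double transposition, and commutes with $G_A$. Hence $G_A\subset D_4$. If $\chi_A$ is also reducible, then the orbits of $G_A$ have size at most $2$, and $A$ is counted by $E_4(S_2\times S_2,H)$. By Lemma~\ref{balanced}, Proposition~\ref{nofixed} and (\ref{Zbound}), there are therefore $\asymp H^7\log H$ balanced matrices with $|A|\leq H$ and $\chi_A$ irreducible. By Proposition~\ref{nofixed}, only $O(H^{41/6+\epsilon})$ unbalanced matrices with $|A|\leq H$ have $\chi_A$ irreducible and $G_A\subset D_4$. This proves Theorem~\ref{main4}. $\Box$

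\begin{thebibliography}{99}

\bibitem{Al}
L.\ Alp\"oge et al., {\it Uniform Bombieri--Lang}, formal proof in Lean (2026); see \cite[Theorem~2.16 and Remark~2.17]{BP}.

\bibitem{BP}
O.\ Ben-Porath, Enumerative Galois theory via uniform Bombieri--Lang (2026), {\tt arXiv:2612.46628}.

\bibitem{Bh}
M.\ Bhargava, Galois groups of random integer polynomials and van der Waerden's Conjecture, {\it Ann.\ of Math.} {\bf 201} (2025), 339--377.

\bibitem{BGS}
T.\ Browning, F.\ Gundlach, and W.\ Sawin, Counting matrices with given characteristic polynomial (2026), {\tt arXiv:2610.18226}.

\bibitem{BCSSV}
T.\ Buggenhout, R.\ Cluckers, P.\ Salberger, T.\ Santens, and F.\ Vermeulen, Serre's question on thin sets in projective space, preprint (2025).

\bibitem{Cohen}
S.\ D.\ Cohen, The distribution of Galois groups and Hilbert's irreducibility theorem, {\it Proc.\ Lond.\ Math.\ Soc.} (3) {\bf 43} (1981), 227--250.

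\bibitem{DM}
J.\ D.\ Dixon and B.\ Mortimer, {\it Permutation Groups}, Springer, 1996.

\bibitem{EK}
A.\ Eskin and Y.\ R.\ Katznelson, Singular symmetric matrices, {\it Duke Math.\ J.} {\bf 79} (1995), 515--547.

\bibitem{FJSS}
A.\ Ferber, V.\ Jain, A.\ Sah, and M.\ Sawhney, Random symmetric matrices: rank distribution and irreducibility of the characteristic polynomial, {\it Math.\ Proc.\ Cambridge Philos.\ Soc.} {\bf 174} (2023), 233--246.

\bibitem{Katz}
Y.\ R.\ Katznelson, Singular matrices and a uniform bound for congruence groups of ${\rm SL}_n(\Z)$, {\it Duke Math.\ J.} {\bf 69} (1993), 121--136.

\bibitem{KR}
B.\ Kostant and S.\ Rallis, Orbits and representations associated with symmetric spaces, {\it Amer.\ J.\ Math.} {\bf 93} (1971), 753--809.

\bibitem{Rivin}
I.\ Rivin, Walks on groups, counting reducible matrices, polynomials, and surface and free group automorphisms, {\it Duke Math.\ J.} {\bf 142} (2008), 353--379.

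\bibitem{Slodowy}
P.\ Slodowy, {\it Simple Singularities and Simple Algebraic Groups}, Lecture Notes in Math.\ {\bf 815}, Springer, 1980.

\bibitem{vdw}
B.\ L.\ van der Waerden, Die Seltenheit der reduziblen Gleichungen und der Gleichungen mit Affekt, {\it Monatsh.\ Math.\ Phys.} {\bf 43} (1936), 133--147.

\end{thebibliography}
\end{document}
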